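# Fair and Efficient Allocation of Indivisible Chores Is PPAD-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every instance of indivisible chores with additive costs has an allocation that is envy-free up to one chore (EF1) and Pareto optimal (PO). Whether such an allocation can be found in polynomial time has remained open. We prove that finding one is PPAD-complete. Hardness persists when costs are polynomially bounded integers, all agents have almost the same costs, and envy may be eliminated by removing polynomially many chores. In contrast to goods, there is therefore no pseudopolynomial algorithm unless PPAD ⊆ FP.

## 1. Introduction

There are $n$ agents and $m$ indivisible chores. Agent $i$ has an additive cost function $c_i$ with nonnegative rational values. An allocation $X=(X_1,\dots,X_n)$ is a partition of the chores.

The allocation is **EF$k$** if, for all agents $i,i'$, some $S\subseteq X_i$ with $|S|\le k$ satisfies $c_i(X_i\setminus S)\le c_i(X_{i'})$. It is **PO** if no allocation lowers one agent's cost without raising another's. It is **fPO** if no fractional allocation does so.

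Li, Sun and Xing [LSX24] ask how far fairness and efficiency can be achieved together for chores, and at what computational cost. With each agent's total cost normalized to 1, they find an EF1 allocation of social cost at most 1 in polynomial time. They also show that the best EF1 allocation is NP-hard to approximate, and note that the compatibility of EF1 with Pareto optimality was largely unknown. We determine the complexity of achieving these two properties together.

### Previous results

* **Goods.** EF1 and PO allocations exist [CKM+19] and can be found in pseudopolynomial time [BKV18].
* **Existence for chores.** Mahara [Mah26] proved by a fixed-point argument that EF1 and fPO allocations always exist.
* **Algorithms for chores.** Polynomial algorithms are known in special cases, including constant $n$ [Mah26], bivalued costs [EPS22, GMQ22], and constant $m-n$ [Teh26]. The general problem is stated as open in [Mur26, Teh26].
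* **Hardness.** Known results concern other requirements, such as minimum social cost [LSX24] or prescribed bundle sizes [Teh26].
* **Divisible chores.** A competitive equilibrium with equal incomes is envy-free and PO. It admits an FPTAS [BCM22], and computing a competitive equilibrium exactly is complete for CLS = PPAD ∩ PLS [LMT+26, KMN26].

### New results

**Theorem 1.** There is a constant $c>0$ such that finding a PO allocation that is EF$k$ for $k=\lceil m^c\rceil$ is PPAD-hard. This holds even if all costs are integers in $[1,m^2]$ and any two agents' costs for the same chore are within a factor $1+m^{-c}$.

**Theorem 2.** Finding an EF1 and fPO allocation of additive chores is in PPAD.

Hence, for every fixed $k\ge1$, **finding an EF$k$ and PO allocation is PPAD-complete**, and so is finding an EF$k$ and fPO allocation. For the PO version, membership means polynomial-time reducibility to End-of-Line.

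Theorem 1 has two further consequences.

1. Unless PPAD ⊆ FP, there is no pseudopolynomial algorithm for EF1 and PO. Nor can one find a PO allocation that satisfies the EF1 inequalities up to a factor $1+\eta$ in time polynomial in the input size and $1/\eta$. Indeed, on our instances $\eta<m^{-3}$ gives exact EF1.
2. Unless PPAD = CLS, no polynomial algorithm finds an EF1 and PO allocation even when it is given an exact competitive equilibrium of the divisible instance.

### Idea of the reduction

Most of our chores are tiny, and most agents form a large market for them. Fairness and efficiency force each type of chore to have a wage. A higher wage attracts more workers. It also means a lighter load per worker, so more workers are needed. We cancel these two effects against each other, leaving the gradient of a quadratic function of our choice.

A gradient alone cannot simulate a circuit, which needs signals that travel in one direction. These come from indivisibility. Small teams must take certain larger chores whenever one wage exceeds another. If a team divides these chores unevenly, fairness forces it to do extra work in total.

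The difficulty is that Pareto optimality need not force a team to take chores that it cannot divide evenly. We therefore arrange that an even division *exists*, but encodes a solution of the circuit. Its existence supplies the required Pareto improvements. The allocation then either exhibits an even division, which solves the circuit, or does the extra work, in which case the wages solve the circuit.

Using many similar agents to deduce equal incomes from envy-freeness goes back to Varian [Var76], and Tröbst and Vazirani [TV24] use it for hardness in matching markets. Our cancellation is in the spirit of Smale's embedding of arbitrary dynamics in competitive systems [Sma76].

## 2. Two encodings of a circuit

An instance of **Pure-Circuit** has a set $V$ of $d$ nodes, each the output of exactly one gate. Every gate involves three distinct nodes. A solution assigns each node a value in $\{0,1,\bot\}$ subject to these rules.

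* **NOR** has two inputs and one output. If both inputs are 0, the output is 1. If either input is 1, the output is 0.
* **PURIFY** has one input and two outputs. At least one output is in $\{0,1\}$. If the input is in $\{0,1\}$, both outputs equal it.

A solution always exists, and finding one is PPAD-complete [DFHM24]. Fix an instance.

**Thresholds.** For each node $v$, define an affine function $\ell_v$ on $\mathbb R^V$. For a NOR gate with inputs $u,u'$ and output $v$, let $\ell_v(x)=x_u+x_{u'}-5$. For a PURIFY gate with input $u$ and outputs $v,v'$, let $\ell_v(x)=3-x_u$ and $\ell_{v'}(x)=7-x_u$.

**Lemma 1.** Suppose $x\in[-1,11]^V$ satisfies, for every $v$,
$$\ell_v(x)\ge1\ \Rightarrow\ x_v\le1,\qquad \ell_v(x)\le-1\ \Rightarrow\ x_v\ge9. \tag{1}$$
Assign $v$ the value 0 if $x_v\le1$, the value 1 if $x_v\ge9$, and $\bot$ otherwise. This assignment solves the circuit.

*Proof.* For NOR, two inputs of value 0 give $\ell_v\le-3$, and an input of value 1 gives $\ell_v\ge3$. For PURIFY, input 0 makes both functions at least 2, and input 1 makes both at most $-2$. Finally, $x_u\ge4$ gives $\ell_v\le-1$ and $x_u\le6$ gives $\ell_{v'}\ge1$, so some output is always Boolean. ∎

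**A hidden packing.** Solutions of the circuit can be checked in polynomial time. Apply the Cook–Levin theorem and the standard reductions proving that 3-Partition is strongly NP-complete [GJ79]. Each of these reductions converts witnesses back in polynomial time. We obtain, in polynomial time, polynomially bounded positive integers
$$K,\quad B,\quad \sigma_1,\dots,\sigma_{3K}\le B,\qquad\text{with }\sum_t\sigma_t=KB.$$
A *perfect packing* is a partition of the $\sigma_t$ into $K$ groups, each of sum $B$. One exists because the circuit has a solution. Every perfect packing yields a solution of the circuit in polynomial time.

## 3. The construction

Let $P=\max\{d,K,B,P_0\}$, where $P_0$ is a sufficiently large absolute integer constant. All constants in $O(\cdot)$ are absolute and independent of $P_0$. Set
$$\mu=P^{-7},\quad \varepsilon=P^{-8},\quad E=q=P^{10},\quad G=P^{22},\quad T=P^{25},$$
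$$R=P^{28},\quad \delta=P^{-50},\quad A=P^{110},\quad D=P^{240}.$$
We make no attempt to optimize the exponents. Note that
$$\delta RG=1,\qquad \delta A=RGq,\qquad q^2/R=\varepsilon=\mu/P.$$

Each chore $o$ has a *type* and a *size* $s(o)$. Its cost to agent $i$ is $r_i(o)s(o)$, where the *rate* $r_i(o)$ is a multiple of $1/D$ in $[1,1+60\delta]$. An agent's *load* is the total size of her bundle.

Chores of size $D^{-2}$ are called *grains*. All other chores are *lumps*, and their sizes are multiples of $D^{-2}$.

### Types

There are $q$ types. Each type $j$ has an interval $[L_j,U_j]$ containing 0. For every node $v$, there is a type $a_v$ with interval $[-1,11]$ and a type $b_v$ with interval $[0,10]$. The remaining types have interval $[0,0]$, and one of them is named $0$.

For a vector $z$ indexed by types, put
$$x_v=z_{b_v}-z_0,\qquad e_v(z)=E(z_{a_v}-z_{b_v})-\ell_v(x),\qquad \Psi(z)=\tfrac12\sum_v e_v(z)^2.$$
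Write $\nabla\Psi(z)=\Gamma z+\beta$. The matrix $\Gamma$ is symmetric. Both $\Gamma$ and $\beta$ are integral, with $|\Gamma_{jl}|\le dE^2$ and $|\beta_j|\le7dE$. Adding a constant to every coordinate of $z$ leaves $\Psi$ unchanged, so the rows of $\Gamma$ sum to zero and $\sum_j\beta_j=0$.

For $j\ne l$, let $g_{jl}=G-\Gamma_{jl}$, an integer in $[G/2,2G]$. Then
$$\sum_{l\ne j}g_{jl}(z_j-z_l)=Gq\,z_j-G\sum_l z_l+(\Gamma z)_j. \tag{2}$$

### Market agents

A market agent $i$ has a *surcharge* $\alpha_{ij}\in[0,40]$ for each type $j$. There are two kinds.

* **Anchors.** For each type $j$, there are $A$ anchors with *home* $j$. Their surcharge is 0 on $j$ and $U_l-L_j$ on each $l\ne j$.
* **Switchers.** For each pair of types $j<l$, in a fixed order, and each $t\in\{1,\dots,40Rg_{jl}\}$, there is one switcher. Her surcharge is $t/(Rg_{jl})$ on $j$, 20 on $l$, and 40 on every other type.

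Market agents have rate $1+60\delta$ on every lump. On all grains of type $j$, market agent $i$ has the same rate
$$r_{ij}\in[\,1+\delta\alpha_{ij},\ 1+\delta\alpha_{ij}+\delta^2\,].$$
The exact values are chosen at the end of this section.

### Special agents

Each node $v$ has $T$ *keepers* and $R$ *teams* of $K$ *members* each. These are the *special agents* of $v$. For each team, we create the following chores of type $a_v$:

* one lump of size $3\mu\sigma_t$ for each $t=1,\dots,3K$;
* for each member, grains of total size $1-\mu-3\mu B$, said to be *reserved* for her.

Thus a member's reserved grains, together with one group of a perfect packing, have size exactly $1-\mu$.

A member has rate 1 on her team's lumps, on her own reserved grains, and on all grains of type $b_v$. A keeper of $v$ has rate 1 on all chores of type $a_v$. In all other cases, a special agent has rate $1+50\delta$ on a grain and $1+60\delta$ on a lump.

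There are $qA=P^{120}$ anchors and $O(P^{70})$ other agents. Each lump has size at most $3P^{-6}$. All lumps together have size $3\mu KB\cdot Rd\le3T/P$.

### Supplies

Let $Q'_{a_v}=T$ and $Q'_{b_v}=R(K+\mu)$, and let $Q'_j=0$ for the remaining types. Add unreserved grains until the total size of type $j$ is
$$Q_j=A+20R\sum_{l\ne j}g_{jl}-R\beta_j+Q'_j. \tag{3}$$
This is possible because $Q_j=A+O(RGq)$ far exceeds the size created so far. Counting the agents gives
$$\sum_jQ_j=n+dR\mu. \tag{4}$$

### Breaking ties

Choose the rates $r_{ij}$ so that
$$r_{ij}/r_{il}\ne r_{i'j}/r_{i'l}\quad\text{for all market agents }i\ne i'\text{ and types }j\ne l. \tag{5}$$
To do so, choose them one at a time, agent by agent. Each choice has at least $\delta^2D=P^{140}$ candidates, of which at most $nq=O(P^{130})$ are forbidden.

The construction takes polynomial time, and $D^2\le m\le P^{601}$. Multiplying all costs by $D^3$ makes them integers in $[1,m^2]$. For $c=1/601$, we have $\lceil m^c\rceil\le P$ and $60\delta\le m^{-c}$. It remains to solve the circuit from any allocation that is PO and EF$P$.

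## 4. Proof of Theorem 1

Fix an allocation $X$ that is PO and EF$P$.

### 4.1 Who holds what

**Lemma 2.** Every load is at least $1-O(\delta)$ and at most $1+O(P^{-5})$. An agent with no lump has load $1+O(\delta)$.

*Proof.* Let $s_{\min}$ be the smallest load, and let $M_i$ be the largest size in $X_i$ (zero if $X_i$ is empty). Fairness gives
$$s_{\min}\le s(X_i)\le(1+60\delta)s_{\min}+PM_i.$$
The average of $PM_i$ is at most $PD^{-2}+3T/n=O(\delta)$. By (4), the average load is $1+O(\delta)$. Hence $s_{\min}=1+O(\delta)$, and all claims follow from the displayed inequality. ∎

Since all lumps together have size at most $3T/P$, every node has a keeper who holds grains of total size at least $1/2$.

**Lemma 3.** A lump of a team of $v$ is held by a member of that team or by a keeper of $v$.

*Proof.* Any other holder has rate $1+60\delta$ on the lump and a smaller rate on every grain. Let her give the lump to a keeper of $v$ in exchange for grains of the same total size. She gains. The keeper has rate 1 on the lump and does not lose. This contradicts PO. ∎

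We use the following exchange rule. Suppose $i$ holds a set $S$ of at least $2D$ grains, and $i'$ holds a set $S'$ of at least $2D$ grains. Suppose that $i$ has constant rates $r_1,r_2$ on $S,S'$, respectively, and $i'$ has constant rates $r'_1,r'_2$. Then
$$r_1/r_2\le r'_1/r'_2. \tag{6}$$
Otherwise, exchanging $Dr_2$ grains of $S$ for $Dr_1$ grains of $S'$ leaves $i$ indifferent and strictly helps $i'$.

Call a market agent *mixed* if she holds at least $2D$ grains of each of two types. Every other market agent holds at least $2D$ grains of exactly one type, and we say that she *works on* that type.

A grain is *stray* if it is held by a market agent who works on a different type, or by a special agent whose rate on it is $1+50\delta$.

**Lemma 4.** At most $q^2$ agents are mixed. Every type has an anchor working on it. The stray grains have total size at most $\delta^2$.

*Proof.* If two market agents each held $2D$ grains of both $j$ and $l$, applying (6) in both directions would contradict (5). This proves the first claim.

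The mixed agents and non-anchors have total load $O(P^{70})$. The stray grains held by market agents have total size at most $2nq/D$. Since $Q_j\ge A/2$, some anchor works on $j$.

Suppose a special agent of $v$ holds $2D$ stray grains of one type. Compare her with an anchor working on $a_v$ if she is a keeper, and with an anchor working on $b_v$ if she is a member. The left side of (6) is $1+50\delta$ and the right side is at most $1+41\delta$, a contradiction. So every agent holds fewer than $2D$ stray grains of each type. Their total size is at most $2nq/D\le\delta^2$. ∎

### 4.2 Wages

For each type $j$, choose a reference anchor working on $j$. Define the *wage* $z_j$ by writing her load as $1/(1+\delta z_j)$. By Lemma 2, $z_j=O(1)$. Put $y_j=z_j-z_0$, so that $x_v=y_{b_v}$.

**Lemma 5.** If market agent $i$ works on $j$, then her load is $1/(1+\delta z_j)+O(\delta^2)$, and
$$\alpha_{ij}-z_j\le\alpha_{il}-z_l+O(\delta)\quad\text{for every type }l. \tag{7}$$

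*Proof.* Market agents hold only grains. Removing $P$ grains, or ignoring stray grains, changes a cost by $O(\delta^2)$. Fairness of $i$ towards the reference anchor of $l$ therefore gives
$$r_{ij}\,s(X_i)\le \frac{r_{il}}{1+\delta z_l}+O(\delta^2).$$
Taking $l=j$ gives the upper bound on her load. Fairness of the reference anchor of $j$ towards $i$ gives the lower bound. Substituting the load into the display and expanding to first order in $\delta$ gives (7). ∎

Let $\varphi_j$ be the number of anchors with another home who work on $j$, minus the number of anchors with home $j$ who work on another type. Then $\sum_j\varphi_j=0$.

**Lemma 6.** For every type $j$, we have $L_j-O(\delta)\le y_j\le U_j+O(\delta)$. Moreover,
$$\varphi_j>0\ \Rightarrow\ y_j=U_j+O(\delta),\qquad \varphi_j<0\ \Rightarrow\ y_j=L_j+O(\delta).$$

*Proof.* Take an anchor $i$ working on $j$, and let $h$ be her home. For every $l$,
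$$\alpha_{il}-\alpha_{ij}\le U_l-L_j.$$
This is immediate if $h=j$. If $h\ne j$, the left side is at most $(U_l-L_h)-(U_j-L_h)=U_l-U_j$.

By (7), $y_l-y_j\le U_l-L_j+O(\delta)$ for all $j,l$. Taking either index to be 0 gives the bounds on $y$.

Now suppose an anchor with home $h$ works on $j\ne h$. Applying (7) with $l=h$ gives
$$(U_j-y_j)+(y_h-L_h)\le O(\delta).$$
Both terms are at least $-O(\delta)$, so both are $O(\delta)$. This proves the two implications. ∎

### 4.3 Market clearing

Let $H_j$ be the total size of type $j$ held by special agents, and put $h_j=(H_j-Q'_j)/R$.

**Lemma 7.** For every type $j$,
$$\varphi_j/R=-\partial_j\Psi(z)-h_j+O(\varepsilon). \tag{8}$$

*Proof.* We count the number $n_j$ of market agents working on $j$ in two ways.

By Lemma 6, wages differ by at most 13. By (7), a switcher of the pair $\{j,l\}$ who is not mixed therefore works on $j$ or on $l$. Her choice is determined by the sign of $(\alpha_{ij}-\alpha_{il})-(z_j-z_l)$, unless this quantity is $O(\delta)$. That exception concerns $O(1+\delta Rg_{jl})=O(1)$ switchers of the pair. Allowing for the mixed agents,
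$$n_j=A+\varphi_j+R\sum_{l\ne j}g_{jl}(20+z_j-z_l)+O(q^2). \tag{9}$$

On the other hand, all chores of type $j$ are allocated. Lemmas 4 and 5, together with $n\delta^2=O(q^2)$, give
$$n_j=(1+\delta z_j)(Q_j-H_j)+O(q^2).$$
We have $\delta A=RGq$ and $\delta(Q_j-H_j-A)=O(\delta RGq)=O(q)$. Hence
$$n_j=Q_j-H_j+RGq\,z_j+O(q^2). \tag{10}$$

Equate (9) and (10), and substitute (2) and (3). The terms $RGq\,z_j$ cancel, leaving
$$\varphi_j/R=\lambda-\partial_j\Psi(z)-h_j+O(\varepsilon),\qquad\text{where }\lambda=G\sum_lz_l.$$
Average this equation over the $q$ types. Since $\sum_j\varphi_j=0$, $\sum_j\partial_j\Psi=0$ and $\sum_jh_j=O(dK)$, we get $\lambda=O(dK/q+\varepsilon)=O(\varepsilon)$. ∎

Define a team's *excess* to be its total load minus $K$. Let $W_v$ be the average excess of the $R$ teams of $v$.

**Lemma 8.** For every node $v$,
$$E(z_{a_v}-z_{b_v})=\ell_v(x)+O(P^{-9}), \tag{11}$$
$$\varphi_{b_v}/R=\mu-W_v+O(\varepsilon). \tag{12}$$

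*Proof.* Write $a=a_v$ and $b=b_v$. Apart from stray grains, the special agents of $v$ hold only these two types, and no other special agent holds either. Hence $h_a=O(K)$. By Lemma 2, the keepers of $v$ have total load $T+O(TP^{-5})=T+O(R\varepsilon)$. Therefore
$$h_a+h_b=W_v-\mu+O(\varepsilon). \tag{13}$$

Since $\partial_a\Psi=Ee_v$, equation (8) gives $Ee_v=-\varphi_a/R+O(K)$. If $\varphi_a\ge0$, then $Ee_v\le O(K)$. If $\varphi_a<0$, Lemma 6 gives $y_a-y_b\le-1+O(\delta)$, so $e_v<0$. In both cases $Ee_v\le O(K)$. The symmetric argument gives $Ee_v\ge-O(K)$. Thus $e_v=O(K/E)=O(P^{-9})$, which is (11).

By (11), $y_a-y_b=O(1/E)$. So $y_a$ is bounded away from both ends of $[-1,11]$, and Lemma 6 gives $\varphi_a=0$. Also, applying (11) at every node,
$$\partial_a\Psi+\partial_b\Psi=-\sum_u e_u\,\frac{\partial\ell_u}{\partial x_v}=O(dP^{-9})=O(\varepsilon).$$
Adding (8) for $a$ and $b$, and using (13), gives (12). ∎

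### 4.4 The teams

**Lemma 9.** Consider a team of $v$, and write $a=a_v$ and $b=b_v$.

1. If $\ell_v(x)\le-1$, its excess is $O(K\delta)$.
2. If $\ell_v(x)\ge1$, then either its members hold its lumps in a perfect packing, or its excess is at least $2\mu-O(K\delta)$.

*Proof.* For a switcher $i$ of the pair $\{a,b\}$, put $\theta_i=\alpha_{ia}-\alpha_{ib}$. Any subinterval of $[-1,1]$ of length $1/(6E)$ contains $\theta_i$ for at least
$$RG/(12E)-1-q^2>4K$$
switchers who are not mixed.

*Part 1.* By (11), $z_a-z_b\le-1/(2E)$. Take a switcher who is not mixed and has $\theta_i\in[-1/(3E),-1/(6E)]$. By (7), she works on $b$. Yet her rate on grains of type $a$ is strictly smaller than her rate on grains of type $b$.

Suppose a member holds a lump. By Lemma 3, it belongs to her team. Choose a keeper of $v$ who holds grains of type $a$ of total size at least $1/3$. Make three transfers of equal size:

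* the member gives the lump to the keeper;
* the keeper gives grains of type $a$ to the switcher;
* the switcher gives grains of type $b$ to the member.

The member and the keeper are indifferent, and the switcher gains. This contradicts PO. So no member holds a lump, and Lemma 2 gives the claim.

*Part 2.* By (11), $z_a-z_b\ge1/(2E)$. Call a switcher a *partner* if she is not mixed and has $\theta_i\in[1/(6E),1/(3E)]$. Partners work on $a$, but have a strictly smaller rate on $b$. Together they hold grains of type $a$ of total size greater than $2K$.

Let $F$ consist of the team's lumps that are held outside the team, and the grains reserved for a member that are not held by that member. Its size $f$ is at most $K$. Suppose $f>0$. We construct a Pareto improvement in three steps.

First, choose a set $S$ of grains of type $a$ held by partners, of total size $f$, none of them reserved for this team. Take $F$ from its holders, and compensate them size for size with $S$. No holder of $F$ loses from this replacement. A lump in $F$ was held by a keeper of $v$, who has rate 1 on all of type $a$. A grain in $F$ was not reserved for its holder, so no grain of type $a$ costs her more.

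Second, pool $F$ with all chores that the members hold at rate 1. Let $u_i$ be the size that member $i$ contributes. Lemmas 2–4 give
$$u_i\ge1-O(\delta)>1-\mu.$$
The pool has size $f+\sum_i u_i$. It consists of all the team's lumps, all its reserved grains, and grains of type $b$. Give each member her own reserved grains and the lumps of one group of a perfect packing, which we know exists. These have size $1-\mu$. Add grains of type $b$ from the pool until she has received size $u_i$. Her cost is unchanged.

Third, grains of type $b$ of total size exactly $f$ remain in the pool. Give them to the partners, size for size, in place of $S$. Every partner who supplied part of $S$ strictly gains.

This contradicts PO, so $F$ is empty. The team holds all its lumps, and every member holds all her reserved grains. If the lumps are not perfectly packed, some member holds lumps of total size at least $3\mu(B+1)$. Her load is then at least
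$$1-\mu-3\mu B+3\mu(B+1)=1+2\mu.$$
Every other member has load at least $1-O(\delta)$, which proves the claim. ∎

### 4.5 Decoding

If some team holds its lumps in a perfect packing, that packing yields a solution of the circuit. Otherwise, compute $x$ from the loads of the reference anchors. By Lemma 6, $x\in[-1,11]^V$. We check (1) for each node $v$.

If $\ell_v(x)\ge1$, Lemma 9 gives $W_v\ge2\mu-O(K\delta)$. By (12), $\varphi_{b_v}/R\le-\mu+O(\varepsilon)<0$. Lemma 6 then gives $x_v=O(\delta)\le1$.

If $\ell_v(x)\le-1$, Lemma 9 gives $W_v=O(K\delta)$. By (12), $\varphi_{b_v}/R=\mu+O(\varepsilon)>0$. Lemma 6 then gives $x_v=10+O(\delta)\ge9$.

Lemma 1 now yields a solution of the circuit. All decoding steps take polynomial time, which proves Theorem 1. ∎

## 5. Proof of Theorem 2

We follow the plan of Mahara's existence proof [Mah26]: perturb the costs, find weights by a fixed-point theorem, and then transfer chores locally. We carry it out with polynomially many bits of precision. The notation here is independent of Sections 2–4.

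We use Sperner's lemma in its standard computational form. A circuit labels each point of $\{w\in\mathbb Z_{\ge0}^n:\sum_iw_i=N\}$ with an index $i$ such that $w_i>0$. Here $N$ is given in binary. Finding points $w^1,\dots,w^n$ with labels $1,\dots,n$, at pairwise $\ell_\infty$-distance at most 1, is in PPAD [Pap94, EY10].

Set aside every chore that has cost zero for some agent. Giving it to such an agent at the end preserves EF1 and fPO. After scaling, we may assume that all remaining costs $c_{ij}$ are integers in $[1,C]$.

**Perturbation.** Put
$$\gamma=\frac1{10nmC^n},\qquad \eta=\gamma4^{-nm},\qquad \zeta=\frac{\eta}{8n}.$$
Number the agent–chore pairs by $e(i,j)\in\{1,\dots,nm\}$, and let $c'_{ij}=c_{ij}(1+\eta2^{e(i,j)})$.

Consider a simple cycle in the complete bipartite graph of agents and chores. The alternating sum of $\log c_{ij}$ along it is the logarithm of a ratio of two integers in $[1,C^n]$. It is therefore either zero or at least $C^{-n}/2$ in absolute value.

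The perturbation changes this sum by at most $\gamma$. The first-order part of the change is a nonzero integer multiple of $\eta$, and the remainder is at most $\eta^24^{nm}\le\eta/2$ in absolute value. In either case, the alternating sum of $\log c'_{ij}$ has absolute value at least $\eta/2$.

**Weights.** Let $N=\lceil2nC(1+1/\zeta)\rceil$. At a grid point $w$, let $X(w)$ give each chore $j$ to the first agent minimizing $w_ic'_{ij}$. Label $w$ with an agent minimizing $w_ic'_i(X_i(w))$, breaking ties in favor of larger weight.

The labeling agent has weight at least $N/(2nC)$. To see this, let $h$ have maximum weight. If $h$ receives nothing, the labeling agent also has maximum weight. If $h$ receives a chore, every agent has weight at least $w_h/(2C)$.

So the labeling is valid, and Sperner's lemma gives points $w^1,\dots,w^n$. All their coordinates are at least $1/\zeta$. Corresponding coordinates thus agree within a factor $e^\zeta$.

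Put $w=w^1$, and define prices $p_j=\min_iw_ic'_{ij}$. Let $\mathcal H$ be the bipartite graph of pairs with $w_ic'_{ij}\le e^{2\zeta}p_j$. Each $X(w^t)$ uses only edges of $\mathcal H$. A cycle in $\mathcal H$ would have an alternating sum of $\log c'_{ij}$ of absolute value at most $2n\zeta<\eta/2$. Hence $\mathcal H$ is a forest.

**Transfers.** Let $Z_i$ be the set of chores whose only neighbor is $i$. Let $\tau=\max_ip(Z_i)$, attained by agent $t$, and start with $X=X(w^t)$. Since $w^t$ has label $t$ and $Z_t\subseteq X_t$, every agent $i$ satisfies
$$e^{3\zeta}p(X_i)\ge w^t_ic'_i(X_i)\ge w^t_tc'_t(X_t)\ge e^{-\zeta}\tau.$$

Root every tree of $\mathcal H$ at an agent. Write $\hat p(S)$ for the price of $S$ without its highest-priced chore, with $\hat p(\emptyset)=0$.

If $\hat p(X_i)>\tau$, then $i$ holds a chore that is neither her parent nor in $Z_i$. Pass this chore to one of its child agents. Agent $i$ retains price greater than $\tau$. Repeat while possible. Each chore moves at most once, and at the end
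$$\hat p(X_i)\le\tau\le e^{4\zeta}p(X_h)\quad\text{for all }i,h. \tag{14}$$

**Fairness and efficiency.** For every $j\in X_i$ and every agent $h$,
$$w_ic_{ij}\le e^{2\zeta}p_j,\qquad p_j\le e^\gamma w_hc_{hj}. \tag{15}$$
By (14) and (15), agent $i$'s cost without her highest-priced chore is at most $e^{2\gamma}c_i(X_h)<c_i(X_h)+1$. Costs are integers, so $X$ is EF1.

For every $j\in X_i$ and $h\ne i$, draw an arc $i\to h$ of length $\log(c_{hj}/c_{ij})$. By (15), every simple cycle has length at least $-2n\gamma>-C^{-n}/2$. By the gap noted above, its length is nonnegative.

There are therefore potentials $\pi$ with $\pi_h\le\pi_i+\log(c_{hj}/c_{ij})$ on every arc. Equivalently, each chore $j$ goes to an agent minimizing $e^{-\pi_i}c_{ij}$. Thus $X$ minimizes a positively weighted sum of costs over all fractional allocations, so it is fPO. ∎

## 6. Concluding remarks

Scaling an agent's costs affects neither EF1 nor PO, so both theorems hold in the normalized model of [LSX24]. In our normalized hard instances, every allocation has social cost $1+O(\delta)$. Pareto optimality is thus hard to combine with fairness even when every fair allocation is almost optimal in social cost.

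The reduction does not extend to goods. The cancellation in Lemma 7 uses the fact that a more attractive type of chore needs more agents, whereas a more attractive bundle of goods can be given to fewer. Polynomial-time computation of EF1 and PO for goods remains open. So does the complexity of finding a PO allocation of chores that is EF1 up to a fixed constant factor.
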